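\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\absn}[1]{\|#1\|_{\mathrm{abs}}}

\title{Almost Work-Efficient Parallel Derandomization\\ of the Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm for the Lov\'asz Local Lemma that has almost-linear work and polylogarithmic depth, for every dependency degree.

Consider a $k$-CNF formula of size $N$ in which each clause shares variables with at most $2^{k/(1+\eps)}/e-1$ others, for a constant $\eps>0$. The randomized algorithm of Moser and Tardos satisfies it in near-linear work and polylogarithmic depth. The deterministic algorithms of Chandrasekaran, Goyal, and Haeupler [SODA'10] and Harris [SODA'22] have polylogarithmic depth, but they need $N^{O(1/\eps)}$ work, even when run sequentially. We reduce the work to $N\cdot 2^{O(\sqrt{\log N}\log\log N)}=N^{1+o(1)}$ and keep the depth polylogarithmic. The result extends to bad events given by decision trees whose depth is logarithmic in the dependency degree. With $\tilde O(N^3)$ work and polylogarithmic depth, the same algorithm allows $2^k/(6k^{10})$ occurrences of each variable. This is within a $\poly(k)$ factor of the satisfiability threshold, where earlier NC algorithms lose a factor $2^{\Omega(k)}$.

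The algorithm rounds a fractional assignment by descending an explicit potential. We show that wherever the gradient of this potential is small, its Hessian has many negative eigenvalues. We then find a good direction by applying a polynomial of degree about $\sqrt{\log N}$ to the points of a small-bias sample space.
\end{abstract}

\section{Introduction}

Many randomized algorithms rest on one of two arguments: a concentration bound followed by a union bound, or the Lov\'asz Local Lemma (LLL) \cite{EL75}. Ghaffari and Grunau \cite{GG23} derandomized the first argument in near-linear work and polylogarithmic depth. This paper addresses the second, where a random assignment succeeds only with exponentially small probability.

\paragraph{The local lemma.} We are given independent random bits and a family of \emph{bad events}. Each event has probability at most $p$ and shares variables with at most $D$ events, itself included. If $epD\le1$, some assignment avoids all the events, and the task is to find one. The standard example is a $k$-CNF formula, by which we mean that every clause has exactly $k$ distinct variables. Here $p=2^{-k}$. Such a formula is always satisfiable if each variable occurs at most $(2/e-o(1))2^k/k$ times, and this bound is tight \cite{GST16}.

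\paragraph{Parallel model.} We use the work-depth model. The work of an algorithm is its total number of operations, and its depth is the length of its longest chain of dependent operations. We write $N$ for the input size, and $\tilde O$ hides $\poly(\log N)$ factors.

\subsection{State of the art}

Moser and Tardos \cite{MT10} gave a randomized algorithm for the LLL. With constant slack in the criterion, it solves $k$-CNF instances in $\tilde O(N)$ work and polylogarithmic depth. The deterministic results are weaker.

\begin{itemize}
\item[(1)] Beck \cite{Bec91} and Alon \cite{Alo91} gave sequential and parallel algorithms for $D\le2^{ck}$, with a small constant $c$. Moser and Tardos derandomized their algorithm for constant $D$, with an exponent that grows with $D$. Chandrasekaran, Goyal, and Haeupler \cite{CGH13} handled unbounded $D$ under the criterion $epD^{1+\eps}\le1$. For $m$ clauses, their sequential algorithm takes $\tilde O(m^{3+2/\eps})$ time and their NC algorithm uses $m^{O(1/\eps)}$ processors. The latter also covers decision trees of depth $O(\log D)$. Haeupler and Harris \cite{HH17} and Harris \cite{Har22} improved the depth and the generality, with work still polynomial of degree $O(1/\eps)$. These derandomizations of \cite{MT10} list all witness structures down to probability $1/\poly(N)$, and that list accounts for their work. Linear time is known for dependency graphs of subexponential growth \cite{CGM22}.

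\item[(2)] Work-efficient parallel derandomization is known for Chernoff and Hoeffding bounds \cite{GGR23,GG23}, and for problems such as maximal independent set \cite{Lub88,GJ26}. These methods keep a global expectation under control. Applied to an LLL instance, that approach makes few events occur, but it does not avoid all of them.
\end{itemize}

\subsection{Our results}

We describe an event by a list of disjoint subcubes, such as the accepting leaves of a decision tree. The size $N$ is the number of variables plus the total length of these lists. The bits may be biased, with probabilities given by $O(\log N)$-bit rationals.

\begin{theorem}\label{thm:main}
Fix constants $\eps,c>0$. Consider an LLL instance with $epD^{1+\eps}\le1$, for a given $D\le N$, in which each subcube fixes at most $c\log_2(2D)$ bits. A deterministic parallel algorithm finds an assignment avoiding all bad events, with $N\cdot2^{O(\sqrt{\log N}\log\log N)}$ work and $\poly(\log N)$ depth.

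In particular, this holds for $k$-CNF formulas in which each clause shares variables with at most $2^{k/(1+\eps)}/e-1$ others, where $k$ is part of the input.
\end{theorem}

The criterion is that of \cite{CGH13}, and the exponent of the work falls from $O(1/\eps)$ to $1+o(1)$. To our knowledge, no almost-linear deterministic bound was known for unbounded degree, even sequentially. The theorem also applies to two-coloring $k$-uniform hypergraphs, where each event consists of two subcubes.

\paragraph{Smaller slack.} The algorithm does not need the slack $D^\eps$ in order to have polylogarithmic depth.

\begin{theorem}\label{thm:slack}
A deterministic parallel algorithm of depth $\poly(\log N)$ satisfies a $k$-CNF formula
\begin{itemize}
\item[(a)] with $\tilde O(N^3)$ work, if each variable occurs in at most $2^k/(6k^{10})$ clauses;
\item[(b)] with $N^{1+o(1)}$ work, if $k$ exceeds an absolute constant and each variable occurs in at most $2^{k-k^{0.95}}$ clauses.
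\end{itemize}
\end{theorem}

Both theorems come from the following trade-off.

\begin{theorem}\label{thm:tech}
Consider a CNF formula of size $N$ over independent bits, whose clauses are nonempty and have at most $k$ variables each. Let $\zeta\le1/2$ be the reciprocal of an integer, and let $r=\max\{10,\zeta k\}$. Suppose that every variable $v$ satisfies
\[
\sum_{B\ni v}\Pr[\text{clause $B$ is violated}]\le\tfrac12\,\zeta^re^{-\zeta k}.
\]
Then a satisfying assignment can be found deterministically with depth $\poly(\zeta^{-1}k\log N)$ and work
\[
N\cdot\min\bigl\{N^2,\ 2^{O(\zeta^{-4}\sqrt{\lambda}\log\lambda)}\bigr\}\cdot\poly(\zeta^{-1}k\log N),
\qquad\text{where }\lambda=\Theta(k+\zeta^{-1}\log N).
\]
\end{theorem}

\paragraph{Limitations.} Our work overhead is $N^{o(1)}$, whereas that of \cite{GG23} is polylogarithmic. For unbounded $D$ we do not reach the exact criterion $epD\le1$. We also do not cover events that must read many bits, such as the large sums treated in \cite{GG23,Har22}.

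\subsection{Method Overview}

\paragraph{Penalties.} We maintain a fractional assignment. Each undecided variable $v$ carries a penalty $b_v$. The weight of a clause is its violation probability, multiplied by $e^{b_v}$ for each of its undecided variables. The penalty of $v$ must in turn be large enough to account for the total weight of the clauses containing $v$. This self-consistent condition resembles the variable-based forms of the LLL \cite{KSX12,Har22}, except that we take an $r$-th root of the total weight. Our potential is a soft maximum of these constraints. Once $b_v$ is large enough, $v$ can be rounded for free, because removing its penalty pays for the rounding.

\paragraph{Many descent directions.} With $n$ undecided variables, there are $2n$ coordinates, namely the means and the penalties, and $n$ constraints. On the subspace where no constraint changes to first order, we count the directions of positive curvature by a trace argument. A penalty is a concave function of its variable's mean, and this contributes about $\sum_vb_v$ negative directions. The feedback among the constraints can spoil only about $\sum_vb_v/r$ of them. So when the gradient is small, an $\Omega(\zeta^2)$ fraction of the eigenvalues of the scaled Hessian are at most $-\Omega(\zeta^2)$. This lets many variables move at once, which gives polylogarithmic depth.

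\paragraph{Finding a direction.} The Hessian can be dense, so we only multiply vectors by it. For constant $\zeta$, its spectrum lies in $[-6,O(\log N)]$. Zero is close to one end of this interval, so a polynomial of degree $t\approx\sqrt{\log N}$ separates the negative part of the spectrum from the rest. Applying this polynomial to a random sign vector gives a good direction. We show that a sample space of bias $2^{-O(t)}$ works as well, and we try all its points.

\paragraph{Related techniques.} Dimension counting for rounding goes back to Beck and Fiala \cite{BF81}. Deterministic walks guided by a potential appear in \cite{LRR17}. The recent algorithms for the Kadison--Singer problem \cite{EJ26,Kat26,JSS26} also descend a potential that charges for unfinished coordinates, and they certify negative curvature by second-order estimates. In particular, \cite{EJ26} alternates gradient steps with negative-curvature steps. A count of positive-curvature directions together with row equations appears in \cite{AS26}. Chebyshev filters and trace estimation by sign vectors \cite{Hut90} are standard. What is new here is the potential for the LLL, the count of its negative directions, and their use to bound depth and work together.

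\section{Preliminaries: notations and tools from prior work}

\paragraph{Notations.} Bits take values in $\{-1,1\}$. We identify a clause $B$ with its set of variables, and $\sigma_{Bv}$ is the value of $v$ that falsifies its literal in $B$. For a matrix $A$, we write $\|A\|$ for its operator norm. We write $\absn{A}$ for the operator norm of the matrix with entries $|A_{ij}|$. This second norm is also subadditive and submultiplicative.

\subsection{Small sample spaces}

Call a multiset of vectors in $\{-1,1\}^n$ \emph{$\beta$-biased} if every product of one to four distinct coordinates has average in $[-\beta,\beta]$.

\begin{theorem}[\cite{NN93,AGHP92,ABI86}]\label{thm:bias}
There are explicit $\beta$-biased multisets of size $O((\beta^{-1}\log 2n)^2)$, and explicit $0$-biased multisets of size $O(n^2)$. They can be listed with depth polylogarithmic in the length of the list, and work near-linear in that length.
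\end{theorem}

\subsection{A polynomial filter}

The following standard construction is proved in Appendix~\ref{app:filter}.

\begin{lemma}\label{lem:filter}
Let $0<\gamma\le1/2$ and $\lambda\ge6$. There is an explicit polynomial $\varphi$ of degree $t=O(\gamma^{-2}\sqrt\lambda\log(\lambda/\gamma))$ such that
\[
0\le\varphi\le1\text{ on }[-6,\lambda],\qquad
\varphi\ge\tfrac12\text{ on }[-6,-\gamma],\qquad
\varphi\le\frac{\gamma}{4\sqrt\lambda}\text{ on }[0,\lambda].
\]
Moreover, $\absn{\varphi(A)}\le2^{O(t)}$ whenever $\absn{A}\le2\lambda$.
\end{lemma}

\section{Warm-Up: finding a negative direction deterministically}

We start with a statement about matrices, which is the only place where we remove randomness. We need a vector with a very negative quadratic form and with no large entry.

\begin{lemma}\label{lem:direction}
Let $\gamma,\lambda,t$ be as in Lemma~\ref{lem:filter}, and let $K=400\lambda/\gamma^2$. Let $A$ be a symmetric $2n\times2n$ matrix with spectrum in $[-6,\lambda]$ and $\absn A\le2\lambda$. We can compute a list of $\min\{O(n^2),2^{O(t)}\log^22n\}$ vectors with entries in $[-K,K]$, independently of each other and each by $O(t)$ multiplications with $A$, with the following property. If $A$ has at least $\gamma n$ eigenvalues that are at most $-\gamma$, then some vector $f$ in the list satisfies $f^{\top}Af\le-\gamma^2n/12$.
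\end{lemma}

\begin{proof}
Let $\Phi=\varphi(A)$, so that $\|\Phi\|\le1$. Let $\Gamma=2^{O(t)}$, with $\Gamma\ge1$, be the bound on $\absn\Phi$ from Lemma~\ref{lem:filter}. Take the smaller of the two multisets of Theorem~\ref{thm:bias} for $\beta=(\Gamma K)^{-4}$. For each $h$ in it, compute $u=\Phi h$. Let $u'$ be the part of $u$ on the coordinates with $|u_j|>K$, and put $f=u-u'$ in the list. Expectations below are over $h$.

\paragraph{Before truncation.} Summing over the eigenvalues of $A$,
\[
\operatorname{tr}(\Phi A\Phi)\le-\gamma n\cdot\frac\gamma4+2n\lambda\cdot\frac{\gamma^2}{16\lambda}=-\frac{\gamma^2n}8.
\]
The absolute values of the entries of $\Phi A\Phi$ sum to at most $2n\absn{\Phi A\Phi}\le4n\lambda\Gamma^2$. Hence
\[
\E[u^\top Au]\le-\frac{\gamma^2n}8+4\beta n\lambda\Gamma^2\le-\frac{\gamma^2n}{8}+\frac{\gamma^2n}{100}.
\]

\paragraph{The truncated part.} Let $L_j=\sum_i|\Phi_{ji}|$. Then $\sum_jL_j^2\le2n\Gamma^2$. Each row of $\Phi$ has Euclidean norm at most $1$, so expanding the powers of $u_j$ gives
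\[
\E u_j^2\le1+\beta L_j^2,\qquad \E u_j^4\le3+\beta L_j^4.
\]
If $L_j\le\Gamma K$, then $\E(u'_j)^2\le\E u_j^4/K^2\le4/K^2$. There are at most $2n/K^2$ other indices, and together they contribute at most $2n/K^2+2\beta n\Gamma^2\le4n/K^2$. Thus $\E\|u'\|^2\le12n/K^2$.

Since $\|f\|\le\|u\|\le\sqrt{2n}$, we have $f^\top Af-u^\top Au\le2\lambda\sqrt{2n}\,\|u'\|$. The expectation of the right side is at most $10\lambda n/K=\gamma^2n/40$. Altogether, $\E[f^\top Af]\le-0.09\gamma^2n\le-\gamma^2n/12$.
\end{proof}

\section{The local lemma in polylogarithmic depth}

In this section we prove Theorem~\ref{thm:tech}. We first reduce it to a single descent step (Lemma~\ref{lem:step}), and then prove that lemma. Assume $N\ge2$, and set
\[
Q=\lceil20\ln N\rceil,\qquad q=Q/r,\qquad \Lambda=kQ,\qquad \gamma=\zeta^2/200,\qquad \lambda=5k+12Q/\zeta.
\]

\subsection{The potential}

A \emph{state} consists of a set $V$ of \emph{live} variables, a mean $x_v\in[-1,1]$ for every variable, and a number $z_v>0$ for every $v\in V$. The variables outside $V$ are \emph{fixed}, and they have $x_v=\pm1$. We write $n=|V|$. For live variables $u,v$ and a clause $B$, define
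\begin{align*}
b_v&=z_v\sqrt{1-x_v^2}, &
w_B&=\prod_{v\in B}\frac{1+\sigma_{Bv}x_v}2\cdot\exp\Bigl(\sum_{v\in B\cap V}b_v\Bigr),\\
W_u&=\frac{\zeta^r}2+\sum_{B\ni u}w_B, &
R_u&=\frac{W_u^{1/r}}{z_u},\qquad\qquad \nu_u=R_u^{\,Q}.
\end{align*}
Clauses with $w_B=0$ are already satisfied, and we discard them. For a parameter $\tau>0$, the potential is
\[
\Psi=\frac1q\sum_{u\in V}\nu_u+\tau\sum_{u\in V}b_u.
\]
Initially all variables are live, $x_v$ is the mean of the given bit, and $z_v=\zeta$. Then $w_B\le e^{\zeta k}\Pr[B\text{ is violated}]$. The hypothesis of the theorem gives $W_u\le\zeta^r$, so $R_u\le1$.

Call a live variable \emph{ripe} if $b_v\ge0.7(1-|x_v|)$. To fix it, we set $x_v$ to its sign, taking $+1$ if $x_v=0$, and remove $v$ from $V$.

\begin{lemma}[Fixing is free]\label{lem:fix}
Fixing all ripe variables at once increases no weight $w_B$, and hence does not increase $\Psi$. If $R_uz_u<1$ for all $u\in V$ beforehand, it does not make any clause violated.
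\end{lemma}

\begin{proof}
For $a\in[0,1]$ we have $\ln\frac2{1+a}\le0.7(1-a)$, because the left side is convex and the inequality holds at both endpoints. Consider a ripe $v\in B$. If fixing $v$ makes its literal true, then $w_B$ becomes $0$. Otherwise, the factor $\frac{1+|x_v|}2e^{b_v}\ge1$ of $w_B$ is replaced by $1$.

A newly violated clause $B$ would have weight $1$ afterwards, and so weight at least $1$ before. Any $u\in B$ that was live would then have had $(R_uz_u)^r=W_u\ge1$, a contradiction.
\end{proof}

Call a state \emph{clean} if no variable is ripe and $R_u\le5/4$ for all $u\in V$. In a clean state, every live $v$ satisfies
\begin{equation}\label{eq:clean}
z_v<0.7,\qquad \sqrt{1-x_v^2}\ge\zeta,\qquad \zeta^2/2\le b_v<0.7(1-|x_v|).
\end{equation}
Indeed, $b_v<0.7(1-x_v^2)$ gives $z_v<0.7\sqrt{1-x_v^2}$. Also $W_v\ge\zeta^r/2$ gives $z_v\ge0.8\cdot2^{-1/10}\zeta>0.7\zeta$.

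A \emph{move} is a vector $\xi=(\eta,g)\in\mathbb R^V\times\mathbb R^V$ with $\|\xi\|_\infty\le1/8$. It changes the state by
\[
x_v\leftarrow x_v+(1-x_v^2)\eta_v,\qquad z_v\leftarrow z_ve^{g_v}.
\]
A move keeps every live mean inside $(-1,1)$.

\begin{lemma}[Descent step]\label{lem:step}
In a clean state with $n\ge1$ and $\Psi\le4\tau n$, we can compute a move that lowers $\Psi$ by at least $\tau n/\poly(\Lambda/\zeta)$, within the work and depth bounds of Theorem~\ref{thm:tech}.
\end{lemma}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:tech}, given Lemma~\ref{lem:step}]
First fix the ripe variables of the initial state. This violates no clause, since $R_uz_u\le\zeta<1$. Then run phases $j=0,1,\dots$ until no variable is live.

Let $n_j$ be the number of live variables at the start of phase $j$. Set $U_j=2^jN/q$ and $\tau=U_j/n_j$. During the phase, repeatedly make the move of Lemma~\ref{lem:step} and then fix all ripe variables. The phase ends once $n\le n_j/2$. Hence $j\le\log_2N$ in every phase.

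We claim that each phase starts in a clean state with $\frac1q\sum_u\nu_u\le U_j$. This holds for $j=0$. If it holds for phase $j$, then $\Psi\le2U_j$ at the start, by \eqref{eq:clean}. Neither moves nor fixing increase $\Psi$. Throughout the phase we therefore have $\nu_u\le2qU_j\le2N^2$, and so
\[
R_u\le(2N^2)^{1/Q}\le5/4.
\]
After a move, $z_u<0.7e^{1/8}<0.8$, so $R_uz_u<1$. By Lemma~\ref{lem:fix}, fixing violates no clause. It also leaves a clean state, because ripeness of $v$ depends only on $x_v$ and $z_v$. While the phase lasts we have $\tau n\ge U_j/2$, so $\Psi\le4\tau n$ and Lemma~\ref{lem:step} applies again. At the end, $\frac1q\sum_u\nu_u\le2U_j=U_{j+1}$, which proves the claim.

Each move lowers $\Psi$ by $U_j/\poly(\Lambda/\zeta)$, and $0\le\Psi\le2U_j$. So each phase has $\poly(\Lambda/\zeta)$ moves. When the algorithm stops, all variables are fixed and no clause is violated.
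\end{proof}

\subsection{The derivatives of the potential}

For the rest of this section, fix a clean state. Sums over variables range over live variables. Define
\[
\mu_B=\sum_{u\in B}\nu_u\frac{w_B}{W_u},\qquad
\pi_v=\tau+\sum_{B\ni v}\mu_B,\qquad
\rho_v=\pi_vb_v,\qquad
s_{Bv}=\sigma_{Bv}-x_v-b_vx_v.
\]
By \eqref{eq:clean}, $|s_{Bv}|\le2$ and $b_v|x_v|\le0.175$. For any $\xi=(\eta,g)$, let
\[
y_B=\sum_{v\in B}(s_{Bv}\eta_v+b_vg_v),\qquad \bar y_u=\sum_{B\ni u}\frac{w_B}{W_u}\,y_B.
\]
For vectors indexed by clauses, we use the inner product $\langle y,y'\rangle=\sum_B\mu_By_By'_B$ and its norm $\|\cdot\|_\mu$. Since $\sum_{B\ni u}w_B\le W_u$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:jensen}
\sum_u\nu_u\bar y_u^2\le\|y\|_\mu^2.
\end{equation}

\begin{lemma}\label{lem:deriv}
View $\Psi$ as a function of the move $\xi$. Its gradient $\nabla$ at $\xi=0$ has entries
\begin{equation}\label{eq:grad}
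\nabla^\eta_v=\sum_{B\ni v}\mu_Bs_{Bv}-\tau b_vx_v,\qquad \nabla^g_v=\rho_v-r\nu_v.
\end{equation}
With $\Delta_v=\sum_{B\ni v}\mu_B(\sigma_{Bv}-x_v)^2$, its Hessian form at $\xi=0$ is
\begin{equation}\label{eq:hess}
H(\xi)=\|y\|_\mu^2-\sum_u\nu_u\bar y_u^2+q\sum_u\nu_u(\bar y_u-rg_u)^2-\sum_v\Delta_v\eta_v^2+\sum_v\rho_v\bigl(g_v^2-2x_v\eta_vg_v-\eta_v^2\bigr).
\end{equation}
There is an absolute constant $C\ge1$ such that, if $\|\xi\|_\infty\le\delta\le1/(8\Lambda)$, the first-order and second-order Taylor expansions have errors at most $C(\Lambda\delta)^2\Psi$ and $C(\Lambda\delta)^3\Psi$, respectively.
\end{lemma}

\begin{proof}
Under the move $\theta\xi$, the factor $1+\sigma_{Bv}x_v$ is multiplied by $1+\theta(\sigma_{Bv}-x_v)\eta_v$. The penalty $b_v$ is multiplied by
\[
e^{\theta g_v}\sqrt{1-2\theta x_v\eta_v-\theta^2(1-x_v^2)\eta_v^2}.
\]
Write primes for derivatives at $\theta=0$. We get $b_v'=b_v(g_v-x_v\eta_v)$ and $b_v''=b_v(g_v^2-2x_v\eta_vg_v-\eta_v^2)$. Hence
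\[
(\ln w_B)'=y_B,\qquad (\ln w_B)''=\sum_{v\in B}\bigl(b_v''-(\sigma_{Bv}-x_v)^2\eta_v^2\bigr).
\]
It follows that $(\ln W_u)'=\bar y_u$ and
\[
(\ln W_u)''=\sum_{B\ni u}\frac{w_B}{W_u}\bigl(y_B^2+(\ln w_B)''\bigr)-\bar y_u^2.
\]
Since $\ln\nu_u=q(\ln W_u-r\ln z_u)$ and $\ln z_u$ is linear in $\theta$,
\[
\nu_u'/q=\nu_u(\bar y_u-rg_u),\qquad \nu_u''/q=\nu_u\bigl((\ln W_u)''+q(\bar y_u-rg_u)^2\bigr).
\]
Summing over $u$ and adding the derivatives of $\tau\sum_vb_v$ gives \eqref{eq:grad} and \eqref{eq:hess}.

For $\theta\in[0,1]$ and $1\le i\le3$, the same formulas show that the $i$-th derivative of $b_v$ is $O(\delta^i)b_v$, and that of $\ln w_B$ is $O(k\delta^i)$. The $i$-th derivative of $\ln W_u$ is then $O((k\delta)^i)$, and that of $\ln\nu_u$ is $O((\Lambda\delta)^i)$. In particular $\nu_u$ changes by only a constant factor along the move. So the $i$-th derivative of $\Psi$ is $O((\Lambda\delta)^i)\Psi$, which bounds the errors.
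\end{proof}

We now scale the Hessian. Let $\omega_v=\pi_v+r\nu_v$ and $\|\xi\|_\omega^2=\sum_v\omega_v(\eta_v^2+g_v^2)$. Let $\Omega$ be the diagonal matrix of this form. Identifying $H$ with its symmetric matrix, put $A=\Omega^{-1/2}H\Omega^{-1/2}$.

\begin{lemma}\label{lem:norm}
The spectrum of $A$ lies in $[-6,\lambda]$, and $\absn A\le2\lambda$. Multiplying a vector by $A$ takes $O(N)$ arithmetic operations, arranged in depth $O(\log N)$.
\end{lemma}

\begin{proof}
We have $y_B^2\le5k\sum_{v\in B}(\eta_v^2+g_v^2)$, so $\|y\|_\mu^2\le5k\|\xi\|_\omega^2$. By \eqref{eq:jensen} and $qk\le Q/\zeta$, the third term of \eqref{eq:hess} is at most
\[
2q\|y\|_\mu^2+2Q\sum_ur\nu_ug_u^2\le(11Q/\zeta)\|\xi\|_\omega^2.
\]
Since $\Delta_v\le4\pi_v$ and $\rho_v\le0.7\pi_v$, the last two terms have total absolute value at most $6\|\xi\|_\omega^2$. This gives the upper bound $\lambda$. The lower bound $-6$ follows because the first three terms have a nonnegative sum, by \eqref{eq:jensen}.

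The same estimates hold if we replace every coefficient in $y_B$ and in \eqref{eq:hess} by its absolute value. Hence $\absn A\le10k+11Q/\zeta+6\le2\lambda$. Finally, $H$ is assembled from $2\times2$ blocks, diagonal scalings, and the maps $\xi\mapsto y$ and $y\mapsto\bar y$ with their transposes. Each of these has $O(N)$ nonzero entries.
\end{proof}

\subsection{Counting the negative directions}

The next lemma is the core of the proof.

\begin{lemma}\label{lem:count}
If $\|\nabla\|_1\le\gamma^2\tau n$, then $A$ has at least $\gamma n$ eigenvalues that are at most $-\gamma$.
\end{lemma}

\begin{proof}
We construct a subspace of dimension at least $\gamma n$ on which $H(\xi)\le-\gamma\|\xi\|_\omega^2$.

\paragraph{Regular variables.} Call $v$ \emph{regular} if $|\nabla^\eta_v|+|\nabla^g_v|\le\gamma\tau$. Let $n'$ be the number of regular variables, so that $n-n'\le\gamma n$. By \eqref{eq:clean}, $\gamma\tau\le\rho_v/100$ for every $v$. Let $S_v=\sum_{B\ni v}\mu_Bs_{Bv}^2$. We claim that every regular $v$ satisfies
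\begin{equation}\label{eq:regular}
0.99\rho_v\le r\nu_v\le1.01\rho_v,\qquad \Delta_v\ge S_v-0.01\rho_v,\qquad S_v\le1.02\pi_v.
\end{equation}
The first statement follows from \eqref{eq:grad}. For the others, put $m_v=\sum_{B\ni v}\mu_Bs_{Bv}=\nabla_v^\eta+\tau b_vx_v$. Since $\sigma_{Bv}-x_v=s_{Bv}+b_vx_v$,
\[
\Delta_v\ge S_v+2b_vx_vm_v\ge S_v-2b_v|x_v|\,|\nabla^\eta_v|\ge S_v-0.01\rho_v.
\]
As $B$ varies, $s_{Bv}$ takes two values at distance $2$. Its variance under the weights $\mu_B$, normalized by their total $\pi_v-\tau$, is thus at most $1$. Its mean has absolute value at most $2$. Therefore
\[
S_v\le(\pi_v-\tau)+2|m_v|\le\pi_v-\tau+0.35\tau+0.02\rho_v\le1.02\pi_v.
\]

\paragraph{The subspace on which no constraint moves.} Let $\K$ consist of the vectors $\xi$ that vanish on the irregular variables and satisfy $\bar y_u=rg_u$ for all $u\in V$. Then $\dim\K\ge2n'-n$. From here on, $\xi\in\K$ and sums over $v$ range over the regular variables. Define two quadratic forms on $\K$:
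\[
Y=\|y\|_\mu^2-\frac12\sum_u\nu_u\bar y_u^2,\qquad
M=\sum_v(S_v+0.67\rho_v)\eta_v^2+\frac12\sum_v\rho_vg_v^2.
\]
The form $M$ is positive definite. By \eqref{eq:jensen}, \eqref{eq:regular}, and $r\ge10$,
\begin{equation}\label{eq:Y}
Y\ge\frac12\|y\|_\mu^2,\qquad
\frac12\sum_u\nu_u\bar y_u^2=\frac12\sum_vr^2\nu_vg_v^2\ge4.95\sum_v\rho_vg_v^2.
\end{equation}
The third term of \eqref{eq:hess} vanishes on $\K$. Using $2|\eta g|\le0.3\eta^2+\frac{10}3g^2$, we get
\begin{align}
H&\le Y-\sum_v(S_v-0.01\rho_v)\eta_v^2-\sum_v\rho_v\bigl(3.95g_v^2+2x_v\eta_vg_v+\eta_v^2\bigr)\notag\\
&\le Y-M-0.02\sum_v\rho_v(\eta_v^2+g_v^2)\ \le\ Y-M-\gamma\|\xi\|_\omega^2.\label{eq:HYM}
\end{align}
The last step uses $\omega_v\le2\pi_v$, which gives $\rho_v\ge\zeta^2\omega_v/4$. So it suffices to find a large subspace on which $Y\le M$.

\paragraph{A bound on $Y$.} Let $\mathbf 1_v$ be the indicator vector of the clauses containing $v$, and let $\ell_B=\sum_{v\in B}s_{Bv}\eta_v$. Then $\ell=y-\sum_vb_vg_v\mathbf 1_v$, so
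\[
\|\ell\|_\mu^2\ge\|y\|_\mu^2-2\sum_vb_vg_v\langle y,\mathbf 1_v\rangle
\ge\|y\|_\mu^2-4.95\sum_v\rho_vg_v^2-\sum_v\frac{b_v\langle y,\mathbf 1_v\rangle^2}{4.95\pi_v}.
\]
With \eqref{eq:Y}, this yields
\begin{equation}\label{eq:key}
Y\le\sum_B\mu_B\ell_B^2+\sum_v\frac{b_v\langle y,\mathbf 1_v\rangle^2}{4.95\pi_v}.
\end{equation}

\paragraph{The count.} Choose a basis of $\K$ that is orthogonal for both $M$ and $Y$. Let $\xi^1,\dots,\xi^d$ be its members with $Y>M$, scaled so that $Y(\xi^i)=1$, and let $\K_+$ be their span. Then $M\le Y$ on $\K_+$, and $Y\le M$ on the span $\K_-$ of the other members.

If a linear functional $F$ satisfies $F^2\le cY$ on $\K_+$, then $\sum_iF(\xi^i)^2\le c$, because the $\xi^i$ are orthonormal for $Y$. We apply this to two kinds of functionals. On $\K_+$, the Cauchy--Schwarz inequality gives
\[
\langle y,\mathbf 1_v\rangle^2\le\pi_v\|y\|_\mu^2\le2\pi_vY,\qquad
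\ell_B^2\le\sum_{v\in B}\frac{s_{Bv}^2}{S_v+0.67\rho_v}\cdot Y,
\]
where the second bound uses $M\le Y$. Summing \eqref{eq:key} over $\xi^1,\dots,\xi^d$, we obtain
\[
d\le\sum_v\frac{S_v}{S_v+0.67\rho_v}+\frac2{4.95}\sum_vb_v.
\]
By \eqref{eq:regular} and $b_v<0.7$, we have $S_v+0.67\rho_v\le1.489\pi_v$. Each fraction in the first sum is therefore at most $1-0.449b_v$. Since $2/4.95<0.405$ and $b_v\ge\zeta^2/2$,
\[
d\le n'-0.04\sum_vb_v\le n'-4\gamma n'.
\]
Thus $\dim\K_-\ge2n'-n-d\ge4\gamma n'-\gamma n\ge\gamma n$. By \eqref{eq:HYM}, $\K_-$ is the required subspace.
\end{proof}

\subsection{The descent step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Apply Lemma~\ref{lem:direction} to $A$, which Lemma~\ref{lem:norm} permits. Set
\[
\delta_1=\frac{\gamma^2}{8C\Lambda^2},\qquad \delta_2=\frac{\gamma^2}{200C\Lambda^3K^3}.
\]
The candidate moves are $-\delta_1\operatorname{sign}(\nabla)$, with the sign taken coordinatewise, and $\pm\delta_2\sqrt\tau\,\Omega^{-1/2}f$ for each $f$ in the list. Since $\omega_v\ge\tau$, the latter have entries at most $\delta_2K$ in absolute value. We evaluate $\Psi$ after every candidate, in parallel, and take the best one.

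If $\|\nabla\|_1>\gamma^2\tau n$, then by Lemma~\ref{lem:deriv} and $\Psi\le4\tau n$, the first candidate changes $\Psi$ by at most
\[
-\delta_1\gamma^2\tau n+4C(\Lambda\delta_1)^2\tau n=-\delta_1\gamma^2\tau n/2.
\]
Otherwise, Lemmas~\ref{lem:count} and~\ref{lem:direction} give an $f$ in the list with $f^\top Af\le-\gamma^2n/12$. For one of the two signs, the first-order term is nonpositive. That candidate changes $\Psi$ by at most
\[
-\delta_2^2\gamma^2\tau n/24+4C(\Lambda K\delta_2)^3\tau n\le-\delta_2^2\gamma^2\tau n/48.
\]
In both cases the decrease is at least $\tau n/\poly(\Lambda/\zeta)$.

The filter has degree $t=O(\zeta^{-4}\sqrt\lambda\log\lambda)$, which is $\poly(\Lambda/\zeta)$. Each candidate costs $O(tN)$ operations, arranged in depth $O(t\log N)$. Multiplying by the length of the list gives the claimed work.

\paragraph{Precision.} It suffices to compute with $P=\poly(\Lambda/\zeta)$ bits. In a clean state, the quantities $W_u$, $z_v$, $1-x_v^2$, and $\omega_v$ that we divide by, or take roots or logarithms of, lie between $2^{-\poly(\Lambda/\zeta)}$ and $2^{\poly(\Lambda/\zeta)}$. Evaluating the filter amplifies errors by at most $2^{O(t)}\poly(N\Lambda/\zeta)$. The proof of Lemma~\ref{lem:direction} has enough slack in its constants to allow truncation at any level between $0.99K$ and $K$. Rounding the new state to $P$ bits is a move with entries $O(2^{-P}/\zeta^2)$, whose effect on $\Psi$ is negligible next to the guaranteed decrease. Ripeness is the condition $z_v^2(1+|x_v|)\ge0.49(1-|x_v|)$, which we test exactly.
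\end{proof}

\section{Wrapping up the proofs}

For constant dependency degree we use the following lemma. Appendix~\ref{app:bounded} derives it from Theorem~\ref{thm:tech}, using witness trees of constant size.

\begin{lemma}\label{lem:bounded}
Suppose that $D$ is bounded by a constant, each event depends on a bounded number of bits, and $epD\le1$. Then the events can be avoided within the work and depth bounds of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Turn each subcube into a clause that forbids it. The clauses have at most $k=\lceil c\log_2(2D)\rceil=O(\log N)$ variables. At most $D$ events depend on any one variable, so the clauses containing it have total violation probability at most $pD\le D^{-\eps}$.

Choose the constant $\zeta$ so small that $(\zeta/e)^{\zeta(2c+1)}\ge2^{-\eps/2}$. For $D\ge2$ we have $k\le(2c+1)\log_2D$, and hence
\[
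\tfrac12\zeta^re^{-\zeta k}\ge\tfrac12\zeta^{10}(\zeta/e)^{\zeta k}\ge\tfrac12\zeta^{10}D^{-\eps/2}.
\]
This is at least $D^{-\eps}$ once $D$ exceeds a constant $D_0$. In that case Theorem~\ref{thm:tech} applies with $\lambda=O(\log N)$ and gives the stated bounds.

If $D\le D_0$, then $k$ is bounded. An event has at most $2^k$ disjoint subcubes, so it depends on at most $k2^k$ bits. Lemma~\ref{lem:bounded} applies.

For the statement about $k$-CNF formulas, take $D=\min\{\lfloor2^{k/(1+\eps)}/e\rfloor,N\}$ and keep only $\min\{k,\lceil(1+\eps)\log_2(eD)\rceil\}$ literals of each clause. The shortened clauses have $O(\log 2D)$ variables and violation probability at most $(eD)^{-1-\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
Let $k_1=\lceil c_1\log_2N\rceil$ for a large absolute constant $c_1$. If $k>k_1$, keep only $k_1$ literals of each clause. Every variable then occurs at most $N\le2^{k_1/c_1}$ times, which satisfies both hypotheses with $k_1$ in place of $k$. So we may assume $k=O(\log N)$.

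For (a), we may assume $k\ge2$, as otherwise there are no clauses. Take $\zeta=1/k$. Then $r=10$ and $\frac12\zeta^re^{-\zeta k}\ge1/(6k^{10})$.

For (b), take $\zeta=1/\lceil k^{0.1}\rceil$. For large $k$ we have $r\le k^{0.9}$, and so $\frac12\zeta^re^{-\zeta k}\ge2^{-k^{0.95}}$. Moreover, $\zeta^{-4}\sqrt\lambda\log\lambda=O(\log^{0.95}N\cdot\log\log N)=o(\log N)$.
\end{proof}

\appendix

\section{The polynomial filter}\label{app:filter}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Let $\ell=\lceil\sqrt{\lambda/6}\,\rceil\le2\sqrt{\lambda/6}$, and let $T_\ell$ be the Chebyshev polynomial of degree $\ell$. It satisfies $|T_\ell|\le1$ on $[-1,1]$, and
\[
1+\ell^2h\le T_\ell(1+h)\le\cosh(\ell\sqrt{2h})\qquad\text{for }h\ge0.
\]
Put $\psi(a)=(1+T_\ell(1-2a/\lambda))/30$. Since $\cosh4<29$, we have $0\le\psi\le1$ on $[-6,\lambda]$. Also $\psi\le1/15$ on $[0,\lambda]$, and $\psi\ge1/15+\gamma/90$ on $[-6,-\gamma]$. Define
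\[
\varphi=\sum_{J(1/15+\gamma/180)\le j\le J}\binom Jj\psi^j(1-\psi)^{J-j}.
\]
This is a binomial tail probability. By Hoeffding's inequality, some $J=O(\gamma^{-2}\log(\lambda/\gamma))$ gives the three stated bounds. The degree is $t=\ell J$.

If $\absn A\le2\lambda$, then $\absn{I-2A/\lambda}\le5$. The recurrence $T_{j+1}(a)=2aT_j(a)-T_{j-1}(a)$ gives $\absn{\psi(A)}\le11^\ell$. Hence $\absn{\varphi(A)}\le(1+2\cdot11^\ell)^J=2^{O(t)}$.
\end{proof}

\section{Constant dependency degree}\label{app:bounded}

We use the resampling table of \cite{MT10} and the partial witnesses of \cite{CGH13,HH17}. Those papers exclude witnesses of logarithmic size by a union bound. We exclude witnesses of constant size by Theorem~\ref{thm:tech}.

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
Let each event depend on at most $k_0$ bits, and say that two events \emph{meet} if they share a variable. Put $\bar p=1/(D(1+1/D)^D)$. Then $p\le1/(eD)=(1-\eps_0)\bar p$ for a constant $\eps_0>0$. Let $L$ be a large constant. The \emph{table} consists of $2L$ independent copies of every bit.

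\paragraph{New bad events.} Consider rooted trees whose nodes are labeled by events, such that the label of each child meets that of its parent, and siblings have distinct labels. Call such a tree $T$ a \emph{witness} if $L\le|T|-1<2L$ and no two labels at the same depth meet. A non-root node reads, for each variable $v$ of its label, the copy of $v$ numbered one more than the number of deeper nodes whose labels contain $v$. Different nodes read different copies. Let $E_T$ be the event that the label of every non-root node occurs on the copies it reads. Then
\[
\Pr[E_T]\le p^{|T|-1}\le(1-\eps_0)^L\,\bar p^{\,|T|-1}.
\]

\paragraph{Avoiding them.} Since $\bar p(1+1/D)^D=1/D$, induction on the depth shows that $\sum_T\bar p^{\,|T|}\le1/D$, where the sum is over all trees with a given root label. Now fix a variable $v$, and consider witnesses with a node whose label contains $v$. The path from that node to the root has $j\le2L$ nodes, and there are at most $D^j$ ways to label it. Each node of the path, together with its subtrees off the path, contributes a factor of at most $\bar p(1+1/D)^D=1/D$. So these witnesses have $\sum_T\bar p^{\,|T|}\le2L$.

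The events $E_T$ that read any one table entry therefore have total probability at most $2L(1-\eps_0)^L/\bar p$. For a large enough constant $L$, this is at most $1/(6k^{10})$ with $k=2Lk_0$. Split each $E_T$ into its accepting assignments, which gives clauses with at most $k$ variables. This formula has size $O(N)$ and can be built in near-linear work and polylogarithmic depth. Theorem~\ref{thm:tech} with $\zeta=1/k$ finds a table that avoids every $E_T$, within the required bounds.

\paragraph{Resampling.} Start with the first copy of every bit. In each round, take a maximal independent set of the events that currently occur, using the deterministic near-linear-work algorithm of \cite{Lub88}. Advance all their variables to the next copies. List these resamplings in time order as steps $1,2,\dots$. A \emph{chain} is an increasing sequence of steps in which consecutive events meet. Let $P(i)$ be the set of steps with a chain to $i$, including $i$ itself.

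We claim that $|P(i)|\le L$ for every step $i$. Otherwise, take the first $i$ with $|P(i)|>L$. Before step $i$ each variable has been advanced at most $L$ times, so the table has not run out. The set $P(i)\setminus\{i\}$ is the union of the sets $P(j)$, over the earlier steps $j$ whose events meet that of $i$. Each of these sets has size at most $L$. Adding them one at a time gives a union $I$ with $L\le|I|<2L$.

Make $i$ the root, and attach each $j\in I$ to its successor on a longest chain from $j$ to $i$ within $I\cup\{i\}$. Whenever two steps of $I$ have events that meet, the earlier step is strictly deeper. So this tree $T$ is a witness. Moreover, for $j\in I$, every earlier step whose event meets that of $j$ lies in $I$. Each non-root node therefore reads exactly the copies that were current at its step. Thus $E_T$ occurs, a contradiction.

By maximality, every event resampled in a round after the first meets an event resampled in the round before. A step in round $L+1$ would thus have $|P(i)|>L$. So the process stops after at most $L$ rounds, with an assignment that avoids all bad events.
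\end{proof}

\end{document}
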